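\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kY}{{\mathcal Y}}
\newcommand{\kC}{{\mathcal C}}
\newcommand{\kR}{{\mathcal R}}
\newcommand{\kN}{{\mathcal N}}
\newcommand{\kM}{{\mathcal M}}
\newcommand{\kV}{{\mathcal V}}
\newcommand{\D}{{\mathrm D}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\ma}{{\mathsf a}}
\newcommand{\mb}{{\mathsf b}}
\newcommand{\mn}{{\mathsf n}}
\newcommand{\me}{{\mathsf e}}
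\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\norm}[2]{\lVert #1 \rVert_{#2}}
\newcommand{\abs}[1]{\lvert #1 \rvert}

\begin{document}
\title[Energy cascades and Galerkin truncation]
{Energy cascades in semilinear wave equations and the time horizon of
Galerkin truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Error estimates for Galerkin truncations and Runge--Kutta
discretizations of semilinear wave equations rest on bounds for the
solution in norms stronger than the energy norm.  We determine how
fast these norms can grow for systems on the circle.  First, we
construct a defocusing cubic Klein--Gordon system with constant
coefficients and a real analytic solution whose norm with $\ell$
derivatives beyond the energy space grows exactly like $t^{\ell/2}$.
Thus, unbounded Sobolev orbits occur for a local, autonomous,
energy-subcritical wave equation on a compact domain.  For general
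smooth coercive potentials we prove that the growth is at most
$t^{2\ell/3}$, uniformly under Galerkin truncation, and that this rate
is attained.  In both examples a fixed amount of energy escapes to
infinite frequency.  It follows that $m$ Fourier modes resolve every
smooth solution for times $o(m^{3/2})$ and, in general, no longer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the long-time behavior of smooth solutions of the
semilinear wave equation
\begin{equation}
  \label{e.wave}
  \partial_t^2 u - \partial_x^2 u + \nabla V(u) = 0 \,,
  \qquad u(t,x) \in \R^n \,,
\end{equation}
on the circle $\T = \R/2\pi\Z$.  The potential $V$ is smooth and
coercive, so that conservation of energy bounds $U = (u,\partial_t u)$
in $\kY_0 = H^1 \times L^2$ for all time.  Our concern is the size of
$U(t)$ in the spaces $\kY_\ell = H^{\ell+1} \times H^\ell$ with
$\ell \geq 1$.

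These norms govern the accuracy of discretizations.  Oliver and Wulff
\cite{OW} proved that spectral Galerkin truncation combined with
A-stable Runge--Kutta time stepping converges without a Courant
condition, with constants that depend on a bound for the solution in
some $\kY_\ell$.  Their backward error analysis \cite{WO} yields a
modified energy whose change in one step is exponentially small on
bounded sets of a Gevrey space.  To sum this estimate over many steps,
one has to know that the trajectory stays in such a set.  This leads
to a question about the differential equation itself: do smooth
solutions remain bounded in $\kY_\ell$ and, if not, how fast can they
grow?  The question is an instance of Bourgain's problem on the growth
of Sobolev norms for Hamiltonian equations on compact domains
\cite{Bou96,Bou00}.

We show that boundedness fails even for defocusing cubic
nonlinearities.  There are masses $\mu_j>0$ and a positive definite
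quartic form $V_4$ such that the Klein--Gordon system
\begin{equation}
  \label{e.kg}
  \partial_t^2 u_j - \partial_x^2 u_j + \mu_j^2 \, u_j
  + \partial_j V_4(u) = 0 \,, \qquad j = 1, \dots, n \,,
\end{equation}
has a real analytic solution with
\[
  \norm{U(t)}{\kY_\ell} \asymp (1+\abs t)^{\ell/2}
  \qquad \text{for every } \ell
\]
(Theorem~\ref{t.cubic}).  We also find the largest growth rate that is
possible for \eqref{e.wave}.  Every smooth solution satisfies
\[
  \norm{U(t)}{\kY_\ell} \leq C_\ell \, (1+\abs t)^{2\ell/3} \,,
\]
as do its Galerkin approximations (Theorem~\ref{t.upper}), and there
is a smooth potential with a solution that attains this rate for all
$\ell$ at once (Theorem~\ref{t.sharp}).  Hence, the time for which a
Galerkin space with $m$ modes is guaranteed to resolve a smooth
solution is of the exact order $m^{3/2}$.

The two examples use different mechanisms.  In the first, a wave
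traveling at the speed of light drives a pair of chirped waves of the
approximate form $t^{-1/2} \exp(\ii \sqrt t \cos(x-t))$.  The two
chirps have the same modulus and are coupled to the driver with
opposite signs, so that their reactions on it cancel exactly.  In the
second, a fixed amount of energy concentrates on an interval of length
$t^{-2/3}$ around a light ray.  Both solutions are exact, and no
stability analysis is needed.

We now describe related work.  Polynomial upper bounds for Sobolev
norms go back to Bourgain \cite{Bou96} and Staffilani \cite{Sta}; for
the use of modified energies in this context see \cite{PTV}.  For
small solutions of nonresonant wave equations, the norms stay bounded
over very long times \cite{Bam,CHL1}, which is the basis of the
long-time results for discretizations in \cite{CHL2}.  Other long-time
results for numerical methods avoid higher norms by imposing a Courant
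condition \cite{FG,FMS}; see \cite{GHL} for a survey.

In the opposite direction, Colliander \emph{et al.}\ \cite{CKSTT} and
Guardia and Kaloshin \cite{GK} obtain growth by an arbitrarily large
finite factor for the cubic Schr\"odinger equation on $\T^2$.
Unbounded orbits are known for a wave equation with a modified linear
part \cite{Bou96}, for Schr\"odinger equations with nonlocal
nonlinearities \cite{Hani}, on the noncompact domains
$\R \times \T^d$ with $d \geq 2$ \cite{HPTV}, and for the Szeg\H o
equation \cite{GG}.  For linear equations, growth can be forced by a
prescribed time-dependent potential \cite{Bou99,Del,Mas}.  The
resonance between chirp and driver in our first example is of this
kind, but here the driver is part of the solution.  We are not aware
of an earlier unbounded orbit for an autonomous semilinear wave
equation or system with a smooth, local, coercive potential on the
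circle or on a torus of energy-subcritical dimension.

The strategy of choosing the solution first, and recovering the
potential once the conservation laws are satisfied, is due to Tao.  He
used it, together with the Nash embedding theorem, to prove blowup for
supercritical defocusing wave systems \cite{Tao16} and universality of
potential well dynamics \cite{Tao17}.  In our problem, the solution
stays bounded and its fine scales accumulate at finite values of $u$,
where the potential has to remain smooth.  We overcome this difficulty
by algebraic constructions which make the potential polynomial in the
components that carry the fine scales.

Our examples have many components and are not small, and we make no
claim about their stability.  The scalar case $n=1$ remains open.
Within the class \eqref{e.kg}, our results place the optimal exponent
between $\ell/2$ and $2\ell/3$; for solutions with bounded first
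derivatives it is exactly $\ell/2$.

The plan of the paper is the following.  Section~\ref{s.setting} fixes
the functional setting and contains the upper bounds.  The cubic
example is constructed in Section~\ref{s.cubic}, and the example with
maximal growth in Section~\ref{s.sharp}.  In Section~\ref{s.num}, we
draw conclusions for Galerkin truncations and Runge--Kutta methods.
The appendix collects three algebraic lemmas on the realization of
prescribed forces by polynomial potentials.

\section{Semilinear wave equations on a scale of Hilbert spaces}
\label{s.setting}

We first put \eqref{e.wave} into the abstract form used in \cite{OW}.
We then bound the growth of its solutions and of their Galerkin
approximations.

\subsection{General setting}

We use two conditions on the potential.
\begin{itemize}
\item[(V0)] $V \in \kC^\infty(\R^n)$, and $V(u) \geq c \abs u^2 - C$
for some $c, C>0$.
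\item[(V1)] $V = V_2 + V_4$, where $V_2$ and $V_4$ are positive
definite homogeneous polynomials of degree $2$ and $4$, respectively.
\end{itemize}
Condition (V1) implies (V0).  Under (V1), an orthogonal change of
variables in $\R^n$ turns \eqref{e.wave} into \eqref{e.kg}.  We write
$\Box = \partial_t^2 - \partial_x^2$ and identify $\C$ with the
Euclidean plane.  The notation $X \asymp Y$ means that $X/Y$ is bounded
above and below by positive constants independent of $t$.

Equation \eqref{e.wave} reads $\partial_t U = AU + B(U)$ with
\[
  A = \begin{pmatrix} 0 & 1 \\ \partial_x^2 - 1 & 0 \end{pmatrix}
  \qquad \text{and} \qquad
  B(U) = \begin{pmatrix} 0 \\ u - \nabla V(u) \end{pmatrix} \,.
\]
The operator $A$ is skew-adjoint on
$\kY_0 = H^1(\T;\R^n) \times L^2(\T;\R^n)$.  We equip
$\kY_\ell = D(A^\ell)$ with the norm
$\norm U\ell = \norm{A^\ell U}{\kY_0}$, so that
\begin{equation}
  \label{e.interp}
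  \norm Uk \leq \norm U0^{1-k/\ell} \, \norm U\ell^{k/\ell}
  \qquad \text{for } 0 \leq k \leq \ell \,.
\end{equation}
Let $\P_m$ be the projector onto the Fourier modes with
$1+k^2 \leq m^2$, and let $\Q_m = 1 - \P_m$.  Then
\begin{equation}
  \label{e.tail}
  \norm{\P_m U}1 \leq m \, \norm U0
  \qquad \text{and} \qquad
  \norm{\Q_m U}0 \leq m^{-\ell} \, \norm U\ell \,.
\end{equation}
The Galerkin truncation of \eqref{e.wave} with initial value $U^0$ is
\begin{equation}
  \label{e.galerkin}
  \Box u_m + \P_m \nabla V(u_m) = 0 \,, \qquad U_m(0) = \P_m U^0 \,.
\end{equation}

Both \eqref{e.wave} and \eqref{e.galerkin} conserve the energy
\[
  H(U) = \int_\T \Bigl( \tfrac12 \abs{\partial_t u}^2
         + \tfrac12 \abs{\partial_x u}^2 + V(u) \Bigr) \, \dd x \,.
\]
Under (V0), their solutions are therefore global, and $\norm{U(t)}0$
and $\sup_x \abs{u(t,x)}$ are bounded in terms of $\norm{U^0}0$,
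uniformly in $t$ and $m$.  The map $B$ is smooth from $\kY_\ell$ to
$\kY_{\ell+1}$, with all derivatives bounded on bounded sets.  Hence,
smooth data give smooth solutions, and Duhamel's formula yields the
elementary bound $\norm{U(t)}\ell = O(\abs t^\ell)$.

\subsection{Upper bounds for the growth of higher norms}

The elementary bound can be improved by means of the modified energy
\begin{equation}
  \label{e.El}
  E_\ell(U) = \frac12 \int_\T \Bigl(
    \abs{\partial_x^\ell \partial_t u}^2 + \abs{\partial_x^{\ell+1} u}^2
    + \D^2 V(u) (\partial_x^\ell u, \partial_x^\ell u) \Bigr) \, \dd x \,.
\end{equation}

\begin{theorem}[Growth of higher norms]
\label{t.upper}
Assume \textup{(V0)}, let $\ell \geq 1$, and let $U$ be the solution
of \eqref{e.wave} or of \eqref{e.galerkin} for smooth data $U^0$.
\begin{itemize}
\item[(a)] There is a constant $C$, depending only on $V$, $\ell$, and
a bound for $\norm{U^0}0$, such that
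\[
  \norm{U(t)}\ell
  \leq C \, \bigl( \norm{U^0}\ell + (1+\abs t)^{2\ell/3} \bigr)
  \qquad \text{for all } t \in \R \,.
\]
\item[(b)] If $\partial_t u$ and $\partial_x u$ are bounded on
$\R \times \T$, the exponent $2\ell/3$ can be replaced by $\ell/2$,
with $C$ depending also on this bound.
\end{itemize}
\end{theorem}

\begin{proof}
Set $X = 1 + \norm U\ell$ and $v = (\partial_x u, \partial_t u)$.  By
\eqref{e.interp} and the inequality
$\norm g{L^\infty}^2 \leq C \norm g{L^2} \norm g{H^1}$, we have
\begin{equation}
  \label{e.agmon}
  \norm{\partial_x^k v}{L^2} \leq C \, X^{k/\ell}
  \quad \text{and} \quad
  \norm{\partial_x^k v}{L^\infty} \leq C \, X^{(k+1/2)/\ell}
\end{equation}
for $0 \leq k \leq \ell-1$.  In particular, the last term of
\eqref{e.El} is $O(X^{2-2/\ell})$.  So there is a constant $C_0$ such
that $E_\ell + C_0 \asymp X^2$.

Let $R = \partial_x^\ell (\nabla V(u)) - \D^2 V(u) \, \partial_x^\ell u$.
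Using the equation and integrating by parts, we find
\[
  \frac{\dd E_\ell}{\dd t} = \int_\T \Bigl(
    \tfrac12 \, \D^3 V(u) (\partial_t u, \partial_x^\ell u, \partial_x^\ell u)
    + \partial_x^{\ell-1} \partial_t u \cdot \partial_x R \Bigr) \, \dd x \,.
\]
For \eqref{e.galerkin}, the projector drops out of this computation
because $\partial_t u_m$ lies in its range.  When $\ell=1$, we have
$R=0$.  Otherwise, each term of $R$ contains at least two derivatives
of $u$ as factors, each of order at most $\ell-1$.  Hence, the
integrand is bounded by a finite sum of terms
\begin{equation}
  \label{e.terms}
  C \prod_{i=1}^q \abs{\partial_x^{k_i} v}
  \quad \text{with} \quad q \geq 3 \,, \quad k_i \leq \ell-1 \,, \quad
  \sum_{i=1}^q k_i = 2\ell+1-q \,.
\end{equation}
We estimate two factors in $L^2$ and the others in $L^\infty$.  By
\eqref{e.agmon}, the integral of \eqref{e.terms} is at most
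$C X^{2-q/(2\ell)} \leq C X^{2-3/(2\ell)}$.  Thus,
$(E_\ell+C_0)^{3/(4\ell)}$ has a bounded time derivative, which proves
(a).

Now suppose that $v$ is bounded.  For $\ell \geq 2$, we apply
H\"older's inequality and the Gagliardo--Nirenberg inequality
\[
  \norm{\partial_x^k v}{L^{2(\ell-1)/k}}
  \leq C \, \norm v{L^\infty}^{1-k/(\ell-1)} \,
       \norm v{H^{\ell-1}}^{k/(\ell-1)} \,.
\]
As $\sum k_i \leq 2(\ell-1)$, the integral of \eqref{e.terms} is at
most $C (1+\norm U{\ell-1})^2 \leq C X^{2-2/\ell}$.  The same bound is
obvious for $\ell=1$.  Thus, $(E_\ell+C_0)^{1/\ell}$ has a bounded time
derivative, which proves (b).
\end{proof}

\section{Unbounded orbits for a defocusing cubic system}
\label{s.cubic}

In this section, we prove the following result.

\begin{theorem}[Energy cascade for a cubic Klein--Gordon system]
\label{t.cubic}
There exist $n \in \N$, a potential $V$ satisfying \textup{(V1)}, and
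a real analytic solution $u \colon \R \times \T \to \R^n$ of
\eqref{e.wave} such that, for every $\ell \in \N_0$,
\begin{equation}
  \label{e.half}
  \norm{U(t)}\ell \asymp (1+\abs t)^{\ell/2}
  \qquad \text{for } t \in \R \,.
\end{equation}
The solution is an entire function of $x$, and its first derivatives
are bounded on $\R \times \T$.
\end{theorem}

By Theorem~\ref{t.upper} (b), no solution with bounded first
derivatives can grow faster.  We first write down explicit solutions
of three linear wave equations.  Their time-dependent coefficients are
then generated by spatially constant fields, which gives an autonomous
system with a polynomial potential.  The reduction to the class (V1)
is carried out in the appendix.

\subsection{Chirped waves}

For $\tau \in \R$, set
\[
  \sigma = (1+\tau^2)^{-1/2} \,, \qquad
  \gamma = \tau \sigma \,, \qquad
  r = \sqrt\sigma \,.
\]
Then $\sigma^2+\gamma^2=1$.  With primes denoting derivatives in
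$\tau$, we have $\sigma' = -\sigma^2\gamma$, $\gamma' = \sigma^3$, and
$r'/r = -\sigma\gamma/2$.  Hence,
\begin{equation}
  \label{e.P}
  P \equiv 1 + \frac{r''}r
  = 1 + \tfrac34 \sigma^2\gamma^2 - \tfrac12 \sigma^4
  = \tfrac12 + \tfrac12 \gamma^2 + \tfrac54 \sigma^2\gamma^2 \,,
\end{equation}
so that $\frac12 \leq P \leq 2$.  We set $p = P^{-1/4}$ and define
$\tau(t)$ by
\[
  \dot\tau = p^2 \,, \qquad \tau(0)=0 \,.
\]
All quantities above now become real analytic functions of $t \in \R$,
and $\sigma \asymp (1+\abs t)^{-1}$.

Let $\kR$ be the algebra of functions of $t$ which are real
polynomials in $\sigma$, $\gamma$, and $p$.  Its elements are bounded,
and it contains $1/p = p^3 P$.  It is closed under differentiation,
because
\[
  \dot\sigma = -p^2\sigma^2\gamma \,, \qquad
  \dot\gamma = p^2\sigma^3 \,, \qquad
  \dot p = -\tfrac14 p^5 \dot P \,.
\]
We define $a = r/p$ and $K = r^{-1} \e^{-\ii\tau}$, real phases
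$\Theta_1$ and $\Theta_2$ by $\Theta_1 + \ii\Theta_2 = K \e^{\ii x}$,
and three complex fields
\begin{equation}
  \label{e.fields}
  w_1 = a \, \e^{\ii\Theta_1} \,, \qquad
  w_2 = a \, \e^{\ii\Theta_2} \,, \qquad
  \chi = p^{-1} \, \e^{2\ii(x-\tau)} \,.
\end{equation}

\begin{lemma}
\label{l.chirp}
There are $M, N \in \kR$ and $\nu \in \kR + \ii\kR$ such that
\begin{subequations}
\label{e.linear}
\begin{align}
  \Box w_1 + \bigl( M + \Re(\nu\chi) \bigr) \, w_1 & = 0 \,, \\
  \Box w_2 + \bigl( M - \Re(\nu\chi) \bigr) \, w_2 & = 0 \,, \\
  \Box \chi + N \chi & = 0 \,.
\end{align}
\end{subequations}
Moreover, there is $e \in \kR$ with
$\dot e = a^2 \dot M + \frac12 p^{-2} \dot N$.
\end{lemma}

\begin{proof}
We have $a^2 \dot K = -(r'+\ii r) \, \e^{-\ii\tau}$.  Since $p^4P=1$,
it follows that
\[
  \frac{\dd}{\dd t} (a^2 \dot K)
  = -p^2 \, (r''+r) \, \e^{-\ii\tau}
  = -p^{-2} \, r \, \e^{-\ii\tau} = -a^2 K \,.
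\]
Thus, $\partial_t (a^2 \partial_t \Theta_j) = a^2 \partial_x^2 \Theta_j$.
This says that $\Box w_j / w_j$ is real, so that
\[
  \Box w_j = \bigl( \ddot a/a - (\partial_t\Theta_j)^2
             + (\partial_x\Theta_j)^2 \bigr) \, w_j \,.
\]
With the upper sign for $j=1$ and the lower sign for $j=2$,
\[
  (\partial_t\Theta_j)^2 - (\partial_x\Theta_j)^2
  = \tfrac12 \bigl( \abs{\dot K}^2 - \abs K^2 \bigr)
    \pm \tfrac12 \Re \bigl( (\dot K^2 + K^2) \, \e^{2\ii x} \bigr) \,.
\]
Although $\abs K^2 = 1/\sigma$ is unbounded, both terms on the right
are bounded.  Indeed, $\dot K = p^2 (\frac12\sigma\gamma - \ii) K$, and
\eqref{e.P} gives
\begin{align*}
  \abs{\dot K}^2 - \abs K^2
  & = \frac{p^4}\sigma \bigl( 1 + \tfrac14\sigma^2\gamma^2 - P \bigr)
    = \tfrac12 p^4 \sigma \, (\sigma^2-\gamma^2) \,, \\
  (\dot K^2 + K^2) \, \e^{2\ii\tau}
  & = \frac{p^4}\sigma
      \bigl( P - 1 + \tfrac14\sigma^2\gamma^2 - \ii\sigma\gamma \bigr)
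    = p^4 \bigl( \sigma\gamma^2 - \tfrac12\sigma^3 - \ii\gamma \bigr) \,.
\end{align*}
Further, $\dot a/a = -\frac12 p^2\sigma\gamma - \dot p/p$ lies in $\kR$,
and hence so does $\ddot a/a$.  The equations for $w_1$ and $w_2$
therefore hold with
\[
  M = \tfrac14 p^4\sigma \, (\sigma^2-\gamma^2) - \ddot a/a \,, \qquad
  \nu = \tfrac12 p^5
        \bigl( \sigma\gamma^2 - \tfrac12\sigma^3 - \ii\gamma \bigr) \,.
\]
Since $\abs\chi^2 \, \dot\tau = 1$, the quotient $\Box\chi/\chi$ is
also real, and the equation for $\chi$ holds with
$N = 4p^4 - 4 - p \, \frac{\dd^2}{\dd t^2} p^{-1}$.

Let $e$ be the sum of the energy densities of the three equations
\eqref{e.linear}.  The terms containing $\nu$ cancel because
$\abs{w_1} = \abs{w_2}$, and we obtain
\[
  e = \dot a^2 + \tfrac12 a^2 \bigl( \abs{\dot K}^2 + \abs K^2 \bigr)
      + a^2 M
      + \tfrac12 \bigl( \abs{\partial_t\chi}^2 + \abs{\partial_x\chi}^2
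      + p^{-2} N \bigr) \,.
\]
This does not depend on $x$.  It lies in $\kR$ since $a^2$,
$\dot a/a$, $a^2 \abs K^2$, $\abs{\dot K/K}^2$,
$\abs{\partial_t\chi}^2$, and $\abs{\partial_x\chi}^2$ do.  The energy
of a solution of $\Box w + qw = 0$ with real $q$ changes at the rate
$\frac12 \int \partial_t q \, \abs w^2 \, \dd x$.  Summing over
\eqref{e.linear}, where the terms containing $\nu$ cancel once more, we
obtain the formula for $\dot e$.
\end{proof}

\subsection{An autonomous polynomial system}

The coefficients in \eqref{e.linear} will be generated by the
spatially constant field
\[
  z = \sqrt{\tfrac25} \, \Bigl( \sigma, \ \gamma, \ p, \
      \tfrac1{\sqrt2} (1-p^2), \ \tfrac1{\sqrt2} \gamma p^2, \
      \tfrac{\sqrt5}2 \sigma\gamma p^2 \Bigr) \in \R^6 \,.
\]
The last three components serve only to put $z$ on the unit sphere: by
\eqref{e.P}, $\abs z^2 = \frac25 (1 + \frac12 + p^4P) = 1$.  The
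elements of $\kR$ are precisely the polynomials in $z(t)$.  The next
lemma shows that conservation of energy is the only obstruction to
realizing a force along $z$ by a polynomial potential.

\begin{lemma}
\label{l.curve}
Let $\xi \in \kR^6$, and suppose that $\xi \cdot \dot z$ is the
derivative of an element of $\kR$.  Then there is a polynomial $W$ on
$\R^6$ such that $\nabla W(z(t)) = \xi(t)$ for all $t$.
\end{lemma}

\begin{proof}
Let $\kN \subset \kR^6$ be the set of all $\nabla G(z)$, where $G$ is a
polynomial with $G(z(t)) \equiv 0$.  By the product rule, $\kN$ is an
$\kR$-module.  We compute modulo $\kN$ with the standard basis
$e_1, \dots, e_6$.

The last three components of $z$ are polynomials in the first three.
Hence, $e_4$, $e_5$, and $e_6$ are congruent to $\kR$-linear
combinations of $e_1$, $e_2$, and $e_3$.  The derivative of the
relation $p^4 P(\sigma,\gamma) = 1$ with respect to $p$ is $4/p$, which
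is invertible in $\kR$.  Hence, $e_3$ is congruent to a combination of
$e_1$ and $e_2$.  Finally, $\sigma e_1 + \gamma e_2 \in \kN$, so that
$e_1$ and $e_2$ are congruent to $\gamma \, \mathsf t$ and
$-\sigma \, \mathsf t$, where $\mathsf t = \gamma e_1 - \sigma e_2$.
Altogether, $\kR^6 = \kR \, \mathsf t + \kN$.

Choose a polynomial $W_0$ with
$\xi \cdot \dot z = \frac{\dd}{\dd t} W_0(z)$, and write
\[
  \xi - \nabla W_0(z) = \lambda \, \mathsf t + \nabla G(z)
\]
with $\lambda \in \kR$ and $G(z(t)) \equiv 0$.  Taking the scalar
product with $\dot z$, we obtain
$\lambda \, \mathsf t \cdot \dot z = 0$.  As
$\gamma\dot\sigma - \sigma\dot\gamma = -p^2\sigma^2$ never vanishes,
$\lambda=0$.  So we can take $W = W_0+G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cubic}]
Represent $M$, $N$, and $\nu$ by polynomials in $z$, denoted by the
same letters, and set
\[
  \xi = -\ddot z - a^2 \, \nabla M(z) - \tfrac12 p^{-2} \, \nabla N(z)
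  \in \kR^6 \,.
\]
By Lemma~\ref{l.chirp}, $\xi \cdot \dot z$ is the derivative of
$-\frac12 \abs{\dot z}^2 - e \in \kR$.  Let $W$ be the polynomial from
Lemma~\ref{l.curve}.  With $v = (w_1,w_2,\chi)$, we define on
$\C^3 \times \R^6$ the polynomial
\begin{equation}
  \label{e.poly}
\begin{split}
  \kV(v,z) & = \tfrac12 M(z) \bigl( \abs{w_1}^2 + \abs{w_2}^2 \bigr)
    + \tfrac12 \Re \bigl( \nu(z) \chi \bigr)
      \bigl( \abs{w_1}^2 - \abs{w_2}^2 \bigr) \\
  & \quad + \tfrac12 N(z) \abs\chi^2 + W(z) \,.
\end{split}
\end{equation}
The fields \eqref{e.fields} satisfy $\abs{w_1} = \abs{w_2} = a$, so
that the second term of \eqref{e.poly} exerts no force on $\chi$ or on
$z$.  Hence, $\Box v + \nabla_v \kV = 0$ is the system
\eqref{e.linear}, and $\ddot z + \nabla_z \kV = 0$ is the identity
$\nabla W(z) = \xi$.  Thus, $(v,z)$ solves \eqref{e.wave} with
potential $\kV$.

The potential $\kV$ is a sum of products $\Gamma_i(v) \, \pi_i(z)$ with
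$\deg \Gamma_i \leq 3$.  Along the solution, the factors $\Gamma_i(v)$
equal $a^2$, $0$, $\frac12 p^{-2}$, or $1$.  Moreover,
\[
  \abs v^2 = 2a^2 + p^{-2} \in \kR
  \qquad \text{and} \qquad
  v \cdot \Box v = -2a^2 M - p^{-2} N \in \kR \,.
\]
So Lemma~\ref{l.degree} applies, and then Lemma~\ref{l.defocus}.  They
provide a potential satisfying (V1) and a solution $u$ which consists
of $v$ and of further spatially constant components.  These are
elements of $\kR$, one of which equals $1$, and a harmonic oscillation.
In particular, $u$ is real analytic and entire in $x$.

All components except $w_1$ and $w_2$ are bounded together with all
their derivatives.  Since $a \abs K = 1/p \asymp 1$, $\abs K \geq 1$,
and $\dot a/a$ and $\dot K/K$ are bounded, we have
\[
  \abs{\partial_x^{\ell+1} w_j} + \abs{\partial_x^\ell \partial_t w_j}
  \leq C_\ell \, \abs K^\ell
\]
for all $\ell \geq 0$.  On the other hand,
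\[
  \abs{\partial_x^{\ell+1} w_1}
  = p^{-1} \abs K^\ell \, \abs{\sin(x-\tau)}^{\ell+1}
    + O(\abs K^{\ell-1}) \,.
\]
As $\abs K \asymp (1+\abs t)^{1/2}$ and $\norm{U(t)}\ell \geq 1$, this
proves \eqref{e.half} and the bound on the first derivatives.
\end{proof}

\begin{remark}
Regarded as a function that does not depend on $x_2, \dots, x_d$, the
same $u$ solves the defocusing cubic Klein--Gordon system on $\T^d$.
So Theorem~\ref{t.cubic} holds on tori of every dimension.
\end{remark}

\section{Growth at the maximal rate}
\label{s.sharp}

We now show that the exponent in Theorem~\ref{t.upper} (a) cannot be
lowered.

\begin{theorem}[Energy cascade at the maximal rate]
\label{t.sharp}
There exist $n \in \N$, a potential $V \in \kC^\infty(\R^n)$ which
equals $\frac12 \abs u^2$ outside a compact set, and a smooth solution
of \eqref{e.wave} such that, for every $\ell \in \N_0$,
\[
  \norm{U(t)}\ell \asymp (1+t)^{2\ell/3}
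  \qquad \text{for } t \geq 0 \,.
\]
\end{theorem}

The proof of Theorem~\ref{t.upper} suggests how such a solution must
look.  It has to saturate \eqref{e.agmon}, so that its energy
concentrates, and it has to be driven by the cubic part of the
potential.  We first construct a self-similar solution of this kind in
the plane and then transfer it to the circle.

\subsection{A rotating self-similar solution}

Throughout this section, $\kappa = 20/3$.  We use the null coordinates
$s = (t+x)/2$ and $y = x-t$, in which $\Box = -2\partial_s\partial_y$.

\begin{lemma}
\label{l.selfsimilar}
There exist a cubic form $T$ on a Euclidean space, a one-parameter
group $O(\varphi)$ of orthogonal maps of this space, and a
trigonometric polynomial
$\mn(\vartheta,\varphi) = O(\varphi) \, \mn(\vartheta,0)$ with
$\partial_\vartheta \mn \neq 0$ such that
\begin{equation}
  \label{e.f}
  f = s^{-1/3} \, \mn \bigl( \arctan(s^{2/3} y), \ \kappa \log s \bigr)
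\end{equation}
solves $\Box f + \nabla T(f) = 0$ in the half-plane $s>0$.
\end{lemma}

\begin{proof}
Set $\ma = \cos^2\vartheta$ and $\mb = \sin\vartheta\cos\vartheta$, so
that $\ma' = -2\mb$, $\mb' = 2\ma-1$, and $\mb^2 = \ma(1-\ma)$.  For
$\vartheta = \arctan(s^{2/3}y)$, we have
$\partial_y\vartheta = s^{2/3}\ma$ and
$s\,\partial_s\vartheta = \frac23\mb$.  Hence,
$\Box f = -2s^{-2/3}F$, where
\[
  F = \ma \, \Bigl( \bigl( \tfrac43\ma - 1 \bigr) \, \mn_\vartheta
      + \tfrac23 \mb \, \mn_{\vartheta\vartheta}
      + \kappa \, \mn_{\vartheta\varphi} \Bigr) \,.
\]
We must find $\mn$ and $T$ with $\nabla T(\mn) = 2F$.  By Euler's
identity, this requires
\begin{equation}
  \label{e.compat}
  3 \, F \cdot \dd\mn = \dd (F \cdot \mn) \,.
\end{equation}

Let $\me \colon \T^2 \to \E$ be the vector of exponentials from
Lemma~\ref{l.cubicform}.  By the symmetry of its set of frequencies,
there is $\varepsilon>0$ such that
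$\varepsilon^2 \abs{\dd\me}^2 = 7 \, (\dd\vartheta^2 + \dd\varphi^2)$.
We define $\mn = (\mn^1,\mn^2,\mn^3,\varepsilon\me)$, where
$\mn^1, \mn^2, \mn^3 \in \C \times \R$ are given by
\begin{align*}
  \mn^1 & = \bigl( (1+\ii\cos2\vartheta) \, \e^{\ii\varphi}, \
            \sin2\vartheta \bigr) \,, \\
  \mn^2 & = \sqrt{6/5} \, \bigl( \sin2\vartheta \, \e^{\ii\varphi}, \
            \cos2\vartheta \bigr) \,, \\
  \mn^3 & = \sqrt{1/5} \, \bigl( \cos\vartheta \, \e^{\ii\varphi}, \
            \sin\vartheta \bigr) \,.
\end{align*}
Shifts of $\varphi$ act on $\mn$ by orthogonal maps, $\abs\mn$ is
constant, and
\begin{gather*}
  \abs{\mn_\vartheta}^2 = 4 + \tfrac{24}5 + \tfrac15 + 7 = 16 \,, \qquad
  \mn_\vartheta \cdot \mn_\varphi = -4\mb \,, \\
  \abs{\mn_\varphi}^2
  = (2 - 4\ma + 4\ma^2) + \tfrac{24}5 (\ma - \ma^2) + \tfrac15 \ma + 7
  = 9 + \ma - \tfrac45 \ma^2 \,.
\end{gather*}
Differentiating these relations, we find
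\begin{align*}
  F \cdot \mn
  & = \ma \, \bigl( -\tfrac{32}3 \mb + 4\kappa\mb \bigr) = 16 \, \ma\mb \,, \\
  F \cdot \mn_\vartheta & = \tfrac{16}3 \, \ma \, (4\ma-3) \,, \\
  F \cdot \mn_\varphi
  & = \ma\mb \, \Bigl( -4 \bigl( \tfrac43\ma - 1 \bigr)
      - \tfrac83 (2\ma-1) - \kappa \bigl( 1 - \tfrac85\ma \bigr) \Bigr) = 0 \,.
\end{align*}
Since $(\ma\mb)' = \ma \, (4\ma-3)$, condition \eqref{e.compat} holds.

It remains to construct $T$.  Write $(\mn^1,\mn^2,\mn^3) = L\me$, where
the linear map $L$ involves only frequencies $\alpha$ with
$\abs\alpha_\infty \leq 2$, and split $F = (F^1,F^2)$ according to
$\mn = (L\me,\varepsilon\me)$.  The coefficients in the definition of
$F$ have degree at most $4$, so that $F^1$ has degree at most $6$.  Set
$G = L^T F^1 + \varepsilon F^2$.  Then $G \cdot \me = F \cdot \mn$ and
$G \cdot \dd\me = F \cdot \dd\mn$, and each $G_{-\alpha} \me_\alpha$ has
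degree at most $8$ in each variable.  By Lemma~\ref{l.cubicform}, there
is a cubic form $T_0$ on $\E$ with $\nabla T_0(\me) = G$.  As
$\me_0=1$, there is also a homogeneous quadratic map $Q$ with
$Q(\me) = F^1$.  The cubic form defined by
\[
  T(\hat u, \varepsilon u) = 2 \, T_0(u) + 2 \, Q(u) \cdot (\hat u - Lu)
\]
then satisfies $\nabla T(\mn) = 2F$.
\end{proof}

\subsection{Transfer to the circle}

We cut off $f$ away from the light ray $y=0$.  The resulting defect is
a smooth function of $t^{-1/3}$, $y$, and the phase $\kappa\log t$.  It
is absorbed by additional fields which, as in \cite{Tao16}, are
obtained from Nash's theorem that every closed smooth Riemannian
manifold has a smooth isometric embedding into a Euclidean space
\cite{Nash}.

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
For large $t$ and $x \in \T$, let $y \in [-\pi,\pi)$ represent $x-t$,
and let $s = t+y/2$.  Choose a smooth function $\eta(y)$ with support
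in $(-3,3)$ which equals $1$ on $[-2,2]$.  With $f$ from \eqref{e.f},
the field $v = \eta f$ is smooth on the circle.  Its defect
\begin{equation}
  \label{e.defect}
  \rho = \Box v + \nabla T(v) = \Box(\eta f) - \eta^2 \, \Box f
\end{equation}
is supported in $2 \leq \abs y \leq 3$.

Let $\kM = [-\theta_0,\theta_0] \times \T^2$, with coordinates
$(\theta,y,\varphi)$ and $\theta_0>0$ small.  Functions on $\kM$ become
functions of $(t,x)$ through
\begin{equation}
  \label{e.subst}
  (\theta,y,\varphi) = (t^{-1/3}, \ x-t, \ \kappa\log t) \,.
\end{equation}
Under this substitution, $\Box$ corresponds to $XZ$, where
\[
  X = \theta^3 \bigl( \kappa \, \partial_\varphi
      - \tfrac13 \theta \, \partial_\theta \bigr)
  \qquad \text{and} \qquad
  Z = X - 2\partial_y \,.
\]
The vector fields $X$, $Z$, and $\partial_\varphi$ commute, and they
form a frame where $\theta \neq 0$.  The field $X$ maps
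$\theta^j\kC^\infty$ into $\theta^{j+3}\kC^\infty$.  On functions which
do not depend on $\varphi$, it acts as
$-\frac13\theta^4\partial_\theta$, so that for such functions and
$j \geq 1$ this map is onto.

For $\abs y \geq 1$, we have
\begin{gather*}
  s^{-1/3} = \theta \, (1+\theta^3y/2)^{-1/3} \,, \qquad
  \kappa\log s = \varphi + \kappa\log(1+\theta^3y/2) \,, \\
  \arctan(s^{2/3}y) = \tfrac\pi2 \operatorname{sgn} y
                      - \arctan(s^{-2/3}/y) \,.
\end{gather*}
In this region, $f$ and $v$ are therefore given by functions of
$(\theta,y,\varphi)$ of class $\theta\,\kC^\infty$, on which shifts of
$\varphi$ act through $O(\varphi)$.  We use the last expression in
\eqref{e.defect}, extended by zero, to define $\rho$ on $\kM$.  Then
$\rho \in \theta^4\kC^\infty(\kM)$, and $\beta = \rho \cdot \dd v$ is a
smooth one-form on $\kM$ which is invariant under shifts of $\varphi$.
It satisfies
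\[
  \beta(X) \in \theta^8\kC^\infty
  \qquad \text{and} \qquad
  \beta(Z), \ \beta(\partial_\varphi) \in \theta^5\kC^\infty \,.
\]
Hence, we can successively find functions $b_0 \in \theta^5\kC^\infty$
and $b_1, b_2 \in \theta^2\kC^\infty$ of $(\theta,y)$ such that
\begin{equation}
  \label{e.b}
\begin{gathered}
  X b_0 = \beta(X) \,, \qquad
  X (b_1 - \kappa\theta^3) = \beta(\partial_\varphi) \,, \\
  2X (b_2 - \kappa\theta^3 b_1) = Z b_0 - \beta(Z) \,.
\end{gathered}
\end{equation}
After decreasing $\theta_0$,
\[
  g = \dd\theta^2 + \dd\varphi^2 + 2b_1 \, \dd y \, \dd\varphi
      + (1+b_2) \, \dd y^2
\]
is a Riemannian metric on $\kM$.  We extend it to a three-dimensional
torus containing $\kM$, and let $Y$ be a smooth isometric embedding of
this torus into a Euclidean space.

We claim that the one-form $\alpha = (XZY) \cdot \dd Y + \beta$ is exact
on $\kM$.  Set $e = g(X,X) = \kappa^2\theta^6 + \theta^8/9$, so that
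$Ze = Xe$.  We have
\begin{gather*}
  g(Z,Z) = e + 4 \, (1 + b_2 - \kappa\theta^3b_1) \,, \\
  g(X,\partial_\varphi) = \kappa\theta^3 \,, \qquad
  g(Z,\partial_\varphi) = \kappa\theta^3 - 2b_1 \,.
\end{gather*}
Since the three vector fields commute and $g$ does not depend on
$\varphi$, it follows from \eqref{e.b} that
\begin{align*}
  \alpha(X) & = \tfrac12 Z g(X,X) + \beta(X)
              = X \bigl( \tfrac12 e + b_0 \bigr) \,, \\
  \alpha(Z) & = \tfrac12 X g(Z,Z) + \beta(Z)
              = Z \bigl( \tfrac12 e + b_0 \bigr) \,, \\
  \alpha(\partial_\varphi)
  & = \tfrac12 X g(Z,\partial_\varphi) + \tfrac12 Z g(X,\partial_\varphi)
      + \beta(\partial_\varphi) = 0 \,.
\end{align*}
Thus, $\alpha = \dd(\frac12 e + b_0)$ for $\theta \neq 0$ and, by
continuity, on all of $\kM$.

We can now define the potential.  For $z$ in a tubular neighborhood of
the embedded interior of $\kM$, let $\pi(z) \in \kM$ be such that
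$Y(\pi(z))$ is the nearest point.  Set $\tilde\rho = \rho \circ \pi$ and
\[
  \xi = -XZY + \sum_i v_i \, \nabla\tilde\rho_i(Y) \,.
\]
As $\nabla\tilde\rho(Y)$ vanishes for $\abs y<2$, this is a smooth
function on the interior of $\kM$.  Moreover,
\[
  \xi \cdot \dd Y = -(XZY) \cdot \dd Y + v \cdot \dd\rho
  = \dd(v \cdot \rho) - \alpha = \dd w
\]
with the smooth function $w = v \cdot \rho - \frac12 e - b_0$.  Hence,
\[
  W(z) = w(\pi(z)) + \xi(\pi(z)) \cdot \bigl( z - Y(\pi(z)) \bigr)
\]
satisfies $\nabla W(Y) = \xi$.  We set
\[
  V(v,z) = T(v) - \tilde\rho(z) \cdot v + W(z) \,.
\]
Then $u = (v,Y)$, with $Y$ evaluated at \eqref{e.subst}, solves
\eqref{e.wave} for $t \geq (2/\theta_0)^3$.  Indeed, the equation for
$v$ is \eqref{e.defect}, and the equation for $Y$ is the definition of
$\xi$.  The closure of the range of $u$ is a compact subset of the
domain of $V$.  Away from this set, we use a cutoff to modify and
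extend $V$ so that it equals $\frac12 \abs u^2$ outside a compact set.
Now (V0) holds, and Theorem~\ref{t.upper} gives the upper bounds.

For the lower bounds, note that by \eqref{e.f}, as $t \to \infty$,
\[
  t^{1/3} \, O(-\kappa\log t) \, v \bigl( t, \, t + t^{-2/3}\zeta \bigr)
  \to \mn(\arctan\zeta, 0)
\]
with all derivatives in $\zeta$, uniformly on $[-1,1]$.  The limit is
analytic, bounded, and nonconstant on $\R$, so that none of its
derivatives vanishes identically on $[-1,1]$.  Hence, for large $t$,
\[
  \norm{\partial_x^{\ell+1} v(t)}{L^2}
  \geq c_\ell \, t^{-1/3} \, t^{2(\ell+1)/3} \, t^{-1/3}
  = c_\ell \, t^{2\ell/3} \,.
\]
Finally, we shift the origin of time so that $U(t) \neq 0$ for
$t \geq 0$.
\end{proof}

\section{Consequences for Galerkin and Runge--Kutta discretizations}
\label{s.num}

\subsection{The time horizon of Galerkin truncation}

The quantity $\norm{\Q_m U(t)}0$ is the distance of the solution from
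the Galerkin space.  It bounds from below the error of
\eqref{e.galerkin} and of each of its time discretizations.

\begin{corollary}[Time horizon of the Galerkin spaces]
\label{c.horizon}
The following hold.
\begin{itemize}
\item[(a)] Under \textup{(V0)}, every smooth solution of \eqref{e.wave}
satisfies, for all $\ell$, $m$, and $t$,
\[
  \norm{\Q_m U(t)}0 \leq C_\ell \, \bigl( (1+\abs t)^{2/3}/m \bigr)^\ell \,.
\]
\item[(b)] Let $U$ be the solution from Theorem~\ref{t.sharp} and
$q=3/2$, or the solution from Theorem~\ref{t.cubic} and $q=2$.  Then
there are $c, C>0$ such that
\[
  \norm{\Q_m U(t)}0 \geq c
  \qquad \text{for all } m \in \N \text{ and all } t \geq C m^q \,.
\]
In particular, these orbits are not precompact in the energy space.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from \eqref{e.tail} and Theorem~\ref{t.upper}.  For
(b), we use \eqref{e.interp} and \eqref{e.tail} to obtain
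\[
  \norm U1^2 \leq m^2 \, \norm U0^2 + \norm{\Q_m U}0 \, \norm U2 \,.
\]
Here $\norm U0$ is bounded and
$\norm U1^2 \asymp \norm U2 \asymp (1+t)^{2/q}$.  For $t \geq Cm^q$ with
$C$ large, the first term on the right is at most half of the left-hand
side, and the claim follows.
\end{proof}

\subsection{Long-time bounds for Runge--Kutta methods}

Consider a consistent Runge--Kutta method which is A-stable in the
sense of conditions (RK1) and (RK2) of \cite{OW}, for example a
Gauss--Legendre method.  Let $U_m^j$ be the result of $j$ steps of size
$h$ for \eqref{e.galerkin}.  By \cite[Section~3.2]{OW}, for every smooth
solution and every $T>0$, these iterates exist for $jh \leq T$ when $h$
is small and $m$ is large, and
\begin{equation}
  \label{e.conv}
  \max_{jh \leq T} \, \norm{U_m^j - U(jh)}0 \to 0
\end{equation}
as $h \to 0$ and $m \to \infty$ independently.

\begin{corollary}[Numerical trajectories leave every ball]
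\label{c.exit}
Let $U$ and $q$ be as in Corollary~\ref{c.horizon} \textup{(b)}.  There
is $C>0$ with the following property.  For every $R \geq 1$, all
sufficiently small $h$, and all sufficiently large $m$, we have
$\norm{U_m^j}1 > R$ for some $j$ with $jh \leq CR^q$.
\end{corollary}

\begin{proof}
With $c$ and $C$ from Corollary~\ref{c.horizon} (b), let $k$ be the
smallest integer larger than $2R/c$, and let $T = Ck^q+1$.  For
$jh \in [T-1,T]$, \eqref{e.conv} gives $\norm{\Q_k U_m^j}0 \geq c/2$.
By \eqref{e.tail}, $\norm{U_m^j}1 \geq kc/2 > R$.
\end{proof}

So, even for a defocusing cubic system with entire data, the numerical
trajectory leaves every bounded subset of $\kY_1$, and hence of any
Gevrey space, at a time which does not depend on $h$ and $m$.  The
proof of Theorem~\ref{t.upper} provides a substitute for such a bound.
We state it for the implicit midpoint rule.

\begin{theorem}[Long-time bounds for the midpoint rule]
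\label{t.midpoint}
Assume \textup{(V0)} and let $\norm{U^0}1 \leq R$.  There are
$h_*, c, C>0$, depending only on $V$ and $R$, such that the implicit
midpoint rule applied to \eqref{e.galerkin} satisfies
\[
  \norm{U_m^j}1 \leq C \, (1+jh)^{2/3}
  \quad \text{and} \quad
  \abs{H(U_m^j) - H(U_m^0)} \leq C h^2 \, (1+jh)^{4/3}
\]
for all $m \in \N$, $h \leq h_*$, and $jh \leq c \, h^{-3/2}$.
\end{theorem}

\begin{proof}
We drop the index $m$, write $U^j = (u^j,\dot u^j)$, and set
$X_j = 1 + \norm{U^j}1$.  Suppose that $H(U^i) \leq H(U^0)+1$ for
$i \leq j$, so that these iterates are bounded in $\kY_0$.  For small
$h$, the stage equation $W = (1-\frac h2A)^{-1} (U^j + \frac h2\P_mB(W))$
is solved by contraction in $\kY_0$, uniformly in $m$.  As $A$ is
skew-adjoint and $B$ is bounded from bounded subsets of $\kY_0$ to
$\kY_1$, we have $\norm{U^{j+1}}k \leq \norm{U^j}k + Ch$ for $k=0,1$.

Write $W = (w,\dot w) = \frac12(U^j+U^{j+1})$, so that
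$u^{j+1}-u^j = h\dot w$.  For $k=0,1$, the increment of
$\frac12 \int (\abs{\partial_x^k \dot u}^2 + \abs{\partial_x^{k+1}u}^2)
\, \dd x$ in this step is
\[
  - \int_\T \partial_x^k \bigl( \nabla V(w) \bigr) \cdot
    \partial_x^k (u^{j+1}-u^j) \, \dd x \,.
\]
For $k=0$, Taylor expansion of $V$ about $w$ and \eqref{e.agmon} give
\[
  \abs{H(U^{j+1}) - H(U^j)}
  \leq Ch^3 \int_\T \abs{\dot w}^3 \, \dd x \leq Ch^3 X_j^{1/2} \,.
\]
For $k=1$, the integrand equals
\[
  \tfrac12 \, \D^2V(w) (\partial_x u^{j+1}, \partial_x u^{j+1})
  - \tfrac12 \, \D^2V(w) (\partial_x u^j, \partial_x u^j) \,.
\]
Comparing with \eqref{e.El}, we obtain
\[
  \abs{E_1(U^{j+1}) - E_1(U^j)}
  \leq Ch \, \norm{\dot w}{L^\infty} \leq Ch \, X_j^{1/2} \,.
\]
Since $E_1(U^j)+C_0 \asymp X_j^2$, the quantity $(E_1+C_0)^{3/4}$
increases by at most $Ch$ in each step.  This gives the first estimate
up to step $j+1$, and summation gives the second.  For small $c$ and
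$h_*$, the second estimate implies $H(U^{j+1}) \leq H(U^0)+1$ when
$(j+1)h \leq c\,h^{-3/2}$, which closes the induction.
\end{proof}

\appendix

\section{Polynomial potentials with prescribed gradients}
\label{s.appendix}

The first lemma lowers the degree of a potential.  It uses the familiar
device of introducing monomials as new unknowns.  The Hamiltonian
structure is kept because tensor powers embed the unit sphere
isometrically, up to a constant factor.

\begin{lemma}[Reduction to degree four]
\label{l.degree}
Let $z(t)$ be a smooth curve on the unit sphere of a Euclidean space,
and suppose that the algebra $\kR$ of polynomials in $z(t)$ is closed
under differentiation.  Let $(v(t,x),z(t))$ solve \eqref{e.wave} with a
potential
\[
  \kV(v,z) = \sum_i \Gamma_i(v) \, \pi_i(z) \,,
\]
where the sum is finite, $\Gamma_i$ and $\pi_i$ are polynomials, and
$\deg\Gamma_i \leq 3$.  Assume that $\Gamma_i(v)$, $\abs v^2$, and
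$v \cdot \Box v$ do not depend on $x$ and belong to $\kR$.

Then there are a polynomial $\tilde V$ of degree at most $4$ and a
solution $u$ of $\Box u + \nabla\tilde V(u) = 0$ whose components are
those of $v$ and finitely many elements of $\kR$.  Moreover, there are
affine functions $L_1$ and $L_2$ such that, along this solution,
\begin{equation}
  \label{e.affine}
  \abs u^2 = L_1(u)
  \qquad \text{and} \qquad
  4\tilde V(u) - u \cdot \nabla\tilde V(u) = L_2(u) \,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kR_k$ be the space of polynomials in $z(t)$ of degree at most
$k$.  Choose $d \geq 2$ such that $\deg\pi_i \leq d$ and such that
$\kR_d$ contains $\Gamma_i(v)$, $\abs v^2$, $v \cdot \Box v$,
$\kV(v,z)$, and the components of $\dot z \otimes \dot z$ and of
$\ddot z$.

Let $Y = (Y_1,\dots,Y_d)$, where $Y_k$ is a tensor of order $k$, and
set $\iota(z) = (z, z^{\otimes2}, \dots, z^{\otimes d})$.  The image
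$\Sigma$ of the unit sphere under $\iota$ is the zero set of
\[
  G_1 = \tfrac12 \bigl( \abs{Y_1}^2-1 \bigr)
  \qquad \text{and} \qquad
  G_k = Y_k - Y_{k-1} \otimes Y_1 \,, \quad 2 \leq k \leq d \,.
\]
The components of these maps have linearly independent gradients on
$\Sigma$.  Choose affine functions $\pi_i^\sharp$ with
$\pi_i^\sharp \circ \iota = \pi_i$, let $\Lambda = 1+2+\dots+d$, and set,
along $Y(t) = \iota(z(t))$,
\[
  \xi = -\Lambda^{-1} \ddot Y - \sum_i \Gamma_i(v) \, \nabla\pi_i^\sharp \,.
\]
For $e \perp z$, the relations $\abs z=1$ and $z \cdot \dot z = 0$ imply
$\ddot Y \cdot \D\iota(z) e = \Lambda \, \ddot z \cdot e$.  Hence,
\[
  \xi \cdot \D\iota(z) e = -(\ddot z + \nabla_z\kV) \cdot e = 0 \,.
\]
So $\xi$ is normal to $\Sigma$, and
$\xi = \sum_k \lambda_k \cdot \nabla G_k$ with unique multipliers
$\lambda_k(t)$.

Let a dot between tensors denote contraction over the last indices of
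the first factor.  For $k \geq 2$, we have
$\xi_k = \lambda_k - \lambda_{k+1} \cdot z$, where $\lambda_{d+1}=0$.
The multiplier $\lambda_1$ is found by pairing $\xi$ with
$\D\iota(z)z$.  Thus,
\[
  \lambda_k = \sum_{j=k}^d \xi_j \cdot z^{\otimes(j-k)}
  \quad \text{for } k \geq 2 \,, \qquad
  \lambda_1 = \sum_{j=1}^d j \, \xi_j \cdot z^{\otimes j} \,.
\]
With $Y_0=1$, we have for $0 \leq k \leq j$
\[
  \ddot Y_j \cdot z^{\otimes(j-k)}
  = \ddot Y_k - (j-k) \, \abs{\dot z}^2 \, Y_k \,.
\]
Since the gradients $\nabla\pi_i^\sharp$ are constant, it follows that
all components of all $\lambda_k$ lie in $\kR_{2d}$.  Hence,
$\lambda_k = \lambda_k^\sharp(Y)$ for polynomials $\lambda_k^\sharp$ of
degree at most $2$.  The polynomial
\[
  \tilde V = \sum_i \Gamma_i(v) \, \pi_i^\sharp(Y)
             + \sum_k \lambda_k^\sharp(Y) \cdot G_k(Y)
\]
has degree at most $4$.  Along $(v,Y)$, it satisfies
$\nabla_v\tilde V = -\Box v$ and
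$\nabla_Y\tilde V = -\Lambda^{-1}\ddot Y$.  Regarding $\tilde V$ as a
function of $u = (v,\Lambda^{-1/2}Y)$, we obtain
$\Box u + \nabla\tilde V(u) = 0$.  Finally,
\[
  \abs u^2 = \abs v^2 + d/\Lambda
  \quad \text{and} \quad
  4\tilde V - u \cdot \nabla\tilde V
  = 4\kV + v \cdot \Box v - \abs{\dot z}^2
\]
belong to $\kR_d$, and so are affine functions of $Y$.
\end{proof}

The next lemma makes the potential defocusing at the cost of three more
components.

\begin{lemma}[Reduction to a defocusing system]
\label{l.defocus}
Let $\tilde V$ be a polynomial of degree at most $4$, and let $u$ be a
solution of $\Box u + \nabla\tilde V(u) = 0$ which satisfies
\eqref{e.affine}.  Then there are $\omega>0$ and a potential $V$
satisfying \textup{(V1)} such that $(u,1,\e^{\ii\omega t})$ solves
\eqref{e.wave}.
\end{lemma}

\begin{proof}
Denote the new variables by $u_0 \in \R$ and $\zeta \in \C$.  Define the
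quartic form $\hat V = u_0^4 \, \tilde V(u/u_0)$ and the quadratic forms
\[
  q_j = u_0^2 \, L_j(u/u_0) \,, \qquad
  G_1 = \abs u^2 - q_1 \,, \qquad
  G_2 = u_0^2 - \abs\zeta^2 \,.
\]
With constants $c_1$, $\omega$, and $c_2$ to be chosen in this order,
let
\begin{align*}
  V & = \hat V + \tfrac12 (1-u_0^2) \, q_2
      + \omega^2 \bigl( \tfrac14 \abs\zeta^2 + \tfrac18 \abs\zeta^4 \bigr) \\
    & \quad + (1-\abs\zeta^2) \, (G_1+c_1G_2) + c_2 \, (G_1^2+G_2^2) \,.
\end{align*}
Along $(u,1,\e^{\ii\omega t})$, each term in the second line is a
product of two vanishing factors, and so has zero gradient.  By
\eqref{e.affine}, the gradient of the first line is
$(\nabla\tilde V(u), 0, \omega^2\zeta)$.  Hence, \eqref{e.wave} holds.

The polynomial $V$ contains only terms of degree $2$ and $4$.  Its
quadratic part is
\[
  V_2 = \abs u^2 + c_1u_0^2 + \tfrac12 q_2 - q_1
        + \bigl( \tfrac14\omega^2 - c_1 \bigr) \abs\zeta^2 \,.
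\]
Since $\abs{q_j} \leq C \abs{u_0} (\abs{u_0} + \abs u)$, this is positive
definite when $c_1$ is large and $\omega^2>4c_1$.  Let $S$ be the set of
unit vectors $(u,u_0,\zeta)$ with $G_1=G_2=0$.  On $S$ we have
$\zeta \neq 0$, because otherwise $u_0=0$ and then $u=0$.  So the
quartic part $V_4$ is positive on the compact set $S$ when $\omega$ is
large, regardless of $c_2$.  By compactness, it is then positive on the
whole unit sphere when $c_2$ is large.
\end{proof}

For the last lemma, let $I = \{-18,\dots,18\}^2$ and let
\[
  \E = \{ u \in \C^I \colon u_{-\alpha} = \overline{u_\alpha} \} \,,
  \qquad
  u \cdot u' = \sum_{\alpha \in I} u_\alpha \, u'_{-\alpha} \,.
\]
This is a Euclidean space.  We define $\me \colon \T^2 \to \E$ by
$\me_\alpha(\psi) = \e^{\ii\alpha\cdot\psi}$.

\begin{lemma}[Cubic forms with prescribed gradient on a torus]
\label{l.cubicform}
Let $G \colon \T^2 \to \E$ be such that each $G_{-\alpha}\me_\alpha$ is a
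trigonometric polynomial of degree at most $8$ in each variable, and
such that $3\,G \cdot \dd\me = \dd(G \cdot \me)$.  Then there is a real
cubic form $T$ on $\E$ with $\nabla T(\me) = G$.
\end{lemma}

\begin{proof}
Write $G_{-\alpha}\me_\alpha = \sum_\mu c_\mu(\alpha) \, \me_\mu$, where
$\abs\mu_\infty \leq 8$.  The hypothesis says that, for each $\mu$,
\begin{equation}
  \label{e.moment}
  \sum_{\alpha \in I} c_\mu(\alpha) \, (3\alpha-\mu) = 0 \,.
\end{equation}
We need $u_\alpha \, \partial T/\partial u_\alpha = G_{-\alpha}\me_\alpha$
at $u=\me$.  It suffices to achieve this with a complex cubic form,
because we may then take its real part on $\E$.  For the monomial
$T = u_{\alpha_1}u_{\alpha_2}u_{\alpha_3}$ with
$\alpha_1+\alpha_2+\alpha_3 = \mu$, the left-hand side is
$(\delta_{\alpha_1}+\delta_{\alpha_2}+\delta_{\alpha_3})(\alpha) \, \me_\mu$.
So we must show that $c_\mu$ is a linear combination of these sums of
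Kronecker deltas.  By duality, it is enough to prove that
$\sum_\alpha c_\mu(\alpha) \, g(\alpha) = 0$ for every $g \colon I \to \C$
with
\begin{equation}
  \label{e.triples}
  g(\alpha_1) + g(\alpha_2) + g(\alpha_3) = 0
  \qquad \text{whenever } \alpha_1+\alpha_2+\alpha_3 = \mu \,.
\end{equation}

Let $e$ be a standard basis vector of $\Z^2$, and set
$\Delta(\alpha) = g(\alpha+e) - g(\alpha)$ where this is defined.  If
$\abs{\alpha+\beta}_\infty \leq 9$, then $\gamma = \mu-e-\alpha-\beta$
lies in $I$.  Applying \eqref{e.triples} to $(\alpha+e,\beta,\gamma)$ and
to $(\alpha,\beta+e,\gamma)$, we obtain $\Delta(\alpha) = \Delta(\beta)$.
For every $\alpha \in I$, there is $\beta$ with $\abs\beta_\infty \leq 9$
and $\abs{\alpha+\beta}_\infty \leq 9$.  Hence,
$\Delta(\alpha) = \Delta(\beta) = \Delta(0)$, so that
$g(\alpha) = g(0) + \lambda \cdot \alpha$ for some $\lambda \in \C^2$.
Applying \eqref{e.triples} to $(\mu,0,0)$, we find
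$3g(\alpha) = \lambda \cdot (3\alpha-\mu)$.  The claim now follows from
\eqref{e.moment}.
\end{proof}

\end{document}
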